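\documentclass[12pt]{amsart}

\usepackage{amssymb}
\newcommand{\K}{\Bbbk}
\newcommand{\m}{\mathfrak m}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{An asymptotic form of Fr\"oberg's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fr\"oberg's conjecture predicts the Hilbert function of the quotient of
$\K[x_1,\dots,x_n]$ by $r$ general forms of given degrees, and in
particular the degree $\tau$ in which the quotient first vanishes. We
prove, in characteristic zero, that if $\tau=o(n)$ then the prediction
is exactly right in all degrees below $(1-o(1))(\tau-1)$ and above
$(1+o(1))\tau$. For forms of bounded degree this covers the whole range
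$r/n\to\infty$. We also prove, for all $n$, $r$ and all degrees of the
forms, that the prediction is right up to degree
$\min(n^2/10r,\,n/10^6)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\K[x_1,\dots,x_n]$, with $\K$ an infinite field, and fix integers
$a_1,\dots,a_r\geq 2$. Put
$$\Pi(t)=\prod_{i=1}^r(1-t^{a_i}),\qquad
\frac{\Pi(t)}{(1-t)^n}=\sum_{j\geq0}F_jt^j,$$
and let $\tau$ be the least $j$ with $F_j\leq0$, or $\infty$ if there is
none. Throughout, $I\subseteq S$ is generated by general forms of degrees
$a_1,\dots,a_r$. In 1985 Fr\"oberg \cite{Froberg} proposed a formula for
its Hilbert function.

\begin{conjecture}[Fr\"oberg]\label{c:froberg}
We have $H(S/I,j)=F_j$ for $j<\tau$, and $H(S/I,j)=0$ for $j\geq\tau$.
\end{conjecture}

Our main result confines any failure of the conjecture to a narrow window
of degrees around $\tau$, whenever $\tau$ is small compared with $n$.

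\begin{theorem}\label{t:main}
Suppose that $\operatorname{char}\K=0$ and $n\geq10^7\tau$, and set
$$\varepsilon=200\sqrt{\frac{\tau}{n}\log\frac{n}{\tau}}.$$
Then $H(S/I,j)=F_j$ for all $j\leq(1-\varepsilon)(\tau-1)$, and
$H(S/I,j)=0$ for all $j\geq(1+\varepsilon)\tau$.
\end{theorem}

The degrees $a_i$ need not be equal or bounded, and we have not tried to
optimize the constants. We reach Theorem~\ref{t:main} through a statement
about a single degree $D$, in which the window is measured in the number
of variables. Let $\nu_D(\Pi)$ be the infimum of the real numbers $x$ for
which the coefficients of $1,t,\dots,t^D$ in $e^{xt}\Pi(t)$ are all
positive. It does not depend on $n$.

\begin{theorem}\label{t:variables}
Let $D\geq1$ and $n\geq10^6D$, and set $\eta=\sqrt{(D/n)\log(n/D)}$.
\begin{enumerate}
\item If $\nu_D(\Pi)\leq(1-20\eta)n$, and $\operatorname{char}\K$ is zero
or greater than $D/2$, then $D<\tau$ and $H(S/I,j)=F_j$ for all
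$j\leq D$.
\item If $\nu_D(\Pi)\geq(1+20\eta)n$, then $D\geq\tau$ and $H(S/I,D)=0$,
in every characteristic.
\end{enumerate}
\end{theorem}

Estimating $\nu_D(\Pi)$ gives explicit consequences.

\begin{corollary}\label{c:explicit}
Let $\operatorname{char}\K=0$.
\begin{enumerate}
\item For all $n$ and $a_1,\dots,a_r$, Conjecture~\ref{c:froberg} holds
in every degree $j\leq\min(n^2/10r,\,n/10^6)$.
\item Fix $d\geq2$, let all $a_i=d$, and suppose that $r/n\to\infty$ and
$r/n^d\to0$. Set
$$T=\left(\frac{(d-1)^{d-1}}{d^{d+1}}\cdot\frac{n^d}{r}\right)^{1/(d-1)}.$$
Then $\tau\sim T$, the first degree in which $S/I$ vanishes is
$(1+o(1))T$, and Conjecture~\ref{c:froberg} holds in all degrees outside
an interval of length $o(T)$.
\end{enumerate}
\end{corollary}

Adding forms cannot increase $\tau$, so (2) shows that $\tau=o(n)$
whenever the $a_i$ are bounded and $r/n\to\infty$. Our results do not
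settle the degrees inside the window. They also say nothing when $n$ is
fixed and the $a_i$ are large.

Our starting point was the work of Caviglia and Maclagan \cite{CM} on the
Eisenbud-Green-Harris conjecture \cite{EGH}. That conjecture and
Fr\"oberg's concern the two ends of one question: how do the degrees of
forms in an ideal constrain its Hilbert function? The first gives the
upper bounds for the quotient, and a proof in characteristic zero has now
been announced \cite{OpenAI}. The second gives the lower bounds. Indeed,
by semicontinuity, Theorem~\ref{t:main} shows that $H(S/J,j)\geq F_j$ for
$j\leq(1-\varepsilon)(\tau-1)$ and \emph{every} ideal $J$ generated by
forms of degrees $a_1,\dots,a_r$, and that this bound is attained.
Conjecture~\ref{c:froberg} also underlies the usual complexity estimates
for solving overdetermined polynomial systems, through the assumption of
semi-regularity \cite{BFS}. Corollary~\ref{c:explicit}(2) proves the
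asymptotic degree of regularity predicted by that assumption, which is
$n^2/8r$ for quadrics.

The conjecture is clear for $r\leq n$. It is known for $n\leq3$
\cite{Froberg,Anick}, and for $r=n+1$ in characteristic zero
\cite{Stanley}. For forms of equal degree $d$ it holds in degree $d+1$ by
Hochster and Laksov \cite{HL}, and further criteria appear in
\cite{Aubry,MM,Nenashev}. Boij, Dannetun and Lundqvist \cite{BDL} recently
proved it in degree $d+2$ for $d>2$, and up to degree $2d-1$ for large
$n$; the latter range ends just before the first Koszul relations. Wang
\cite{Wang} treats six forms of large equal degree in four variables,
outside a narrow window of degrees.

The proof trades each form for a fraction of a linear form, at the price
of error terms in lower degrees. The trade is chosen so that the distance
to the threshold $\nu_D$ is almost preserved on average. An exponential
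estimate then shows that the discrepancy in the Hilbert function is less
than one. Being an integer, it is zero.

Several ingredients are borrowed. Lemma~\ref{l:kernel} elaborates the
standard description of the tangent space to a rank locus, and a related
argument of varying one form is in \cite{Nenashev}. Slicing by colons and
sums with a linear form is classical, and is used in \cite{CM,Green}. The
number $\nu_D$ is an instance of Shearer's threshold in the Lov\'asz local
lemma \cite{Shearer}, and the inductions on ratios in
Section~\ref{s:background} come from that subject. The idea of cutting a
problem at this threshold into smaller problems, each again at the
threshold, is modelled on the proof by He, Li, Sun and Zhang \cite{HLSZ}
that Shearer's bound is tight for the quantum local lemma. All the facts
we need are proved below.

\section{Background}\label{s:background}

We write $\m=\langle x_1,\dots,x_n\rangle$, and $H_A(t)$ for the Hilbert
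series of a graded module $A$. The coefficient of $t^j$ in a power series
$E$ is $E_j$, with $E_j=0$ for $j<0$. The notation $E\leq_DE'$ means that
$E_j\leq E'_j$ for all $j\leq D$.

The first lemma bounds the kernel of a general form by the elements of the
quotient that are killed by powers of $\m$.

\begin{lemma}\label{l:kernel}
Let $B$ be a graded quotient of $S$, let $D\geq1$, let $f\in S_a$ be
general, and put $A=B/fB$. For $i\leq D$ let $K_i$ be the dimension of the
kernel of $f\colon B_{i-a}\to B_i$.
\begin{enumerate}
\item We have $\dim A_i\leq\dim B_i-\dim\big(A/(0:_A\m^a)\big)_{i-a}$.
\item If $\operatorname{char}\K$ is zero or greater than $D/a$, then
$$K_i\leq\sum_{c\geq1}\dim(0:_A\m^{ca})_{i-ca}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_c$ be the kernel of $f^c\colon B_{i-ca}\to B_i$. As $f$ is general,
the rank of this map is the largest attained by any $f\in S_a$. So for
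$g\in S_a$ the map $(f+ug)^c$ has the same rank over $\K((u))$ as at
$u=0$. Hence every $w\in Z_c$ is the constant term of some
$w(u)\in B_{i-ca}[[u]]$ with $(f+ug)^cw(u)=0$. Reducing modulo $f$ and
taking the coefficient of $u^c$, we find that $g^cw=0$ in $A$.

For $c=1$ this says that $Z_1$ maps to zero under the surjection
$B_{i-a}\to(A/(0:_A\m^a))_{i-a}$, which proves (1). Under the hypothesis
of (2), the powers $g^c$ span $S_{ca}$ whenever $ca\leq i$, by
polarization. Thus $Z_c$ maps to $(0:_A\m^{ca})_{i-ca}$, with kernel
$Z_c\cap fB=fZ_{c+1}$. This gives
$\dim Z_c\leq\dim(0:_A\m^{ca})_{i-ca}+\dim Z_{c+1}$, and (2) follows by
summing over $c$.
\end{proof}

The rest of this section is numerical.

\begin{definition}
Let $\mathcal P$ be the set of power series
$$P=\exp\Big(-\sum_{k\geq1}b_kt^k/k\Big)\qquad\text{with all }b_k\geq0.$$
A series is \emph{admissible} if it equals $e^{xt}P$ for some
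$x\in\mathbb R$ and $P\in\mathcal P$. A series $E$ is
\emph{$D$-positive} if $E_0,\dots,E_D>0$. For $P\in\mathcal P$ and
$D\geq1$ we put
$$\nu_D(P)=\inf\{x: e^{xt}P\text{ is $D$-positive}\}.$$
\end{definition}

The set $\mathcal P$ is closed under products and contains $1-t^a$ for
every $a\geq1$. If $P\in\mathcal P$ then $1/P$ has nonnegative
coefficients. Multiplying by a series with nonnegative coefficients and
constant term $1$ preserves $D$-positivity. In particular $e^{xt}P$ is
$D$-positive exactly when $x>\nu_D(P)$. For $E=e^{xt}P$ we have
$E_1=x-b_1$ and $\partial E_j/\partial x=E_{j-1}$, and differentiation in
$t$ gives
\begin{equation}\label{e:rec}
jE_j=E_1E_{j-1}-\sum_{k\geq2}b_kE_{j-k}.
\end{equation}

\begin{lemma}\label{l:nu}
Let $P,P'\in\mathcal P$ and $D\geq1$.
\begin{enumerate}
\item We have $b_1=\nu_1(P)\leq\nu_2(P)\leq\cdots$, and
$$\nu_D(P)\leq\nu_D(PP')\leq\nu_D(P)+\nu_D(P').$$
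\item For $z>0$ we have $\nu_D(P)\leq(D+\sum_kb_kz^k)/z$. In particular,
$\nu_D((1-t)^n)\leq(\sqrt n+\sqrt D)^2$.
\item If $\nu_D(\Pi)<n$ then $D<\tau$. If $D<\tau$ then
$\nu_D(\Pi)\leq(\sqrt n+\sqrt D)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the remarks above. For (2), let $x$ be the stated
bound, which we may assume finite, and let $E=e^{xt}P$. If $j\leq D$ and
$E_{l-1}\leq zE_l$ for all $l<j$, then \eqref{e:rec} gives
$jE_j\geq(D/z)E_{j-1}$, so $E_{j-1}\leq zE_j$. Thus $E$ is $D$-positive.
For $P=(1-t)^n$ take $z=\sqrt D/(\sqrt n+\sqrt D)$.

For (3), note that $D<\tau$ means that $F=\Pi/(1-t)^n$ is $D$-positive.
The first claim holds because $F=e^{nt}\Pi\cdot\exp(n\sum_{k\geq2}t^k/k)$.
The second follows from (2), because $e^{xt}\Pi=F\cdot e^{xt}(1-t)^n$.
\end{proof}

\begin{lemma}\label{l:ratios}
Let $E$ be admissible and $D$-positive, and put $y_j=jE_j/E_{j-1}$. Then
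$y_1\geq\dots\geq y_D$, so the ratios $E_j/E_{j-1}$ decrease for
$1\leq j\leq D$. If $D\geq2$, then $y_{D-1}\geq E_1/4$.
\end{lemma}

\begin{proof}
By \eqref{e:rec}, the number $\beta_j=E_1-y_j$ equals
$\sum_{k\geq2}b_kE_{j-k}/E_{j-1}$, so $\beta_2\geq\beta_1=0$. Let
$2\leq j<D$ and suppose that $y_1\geq\dots\geq y_j$. Then
$E_{j+1-k}\geq(E_{j-1}/E_{j-2})E_{j-k}$ for all $k\geq2$, and therefore
$$\beta_{j+1}\geq\frac{E_{j-1}^2}{E_{j-2}E_j}\,\beta_j
\geq\frac{y_{j-1}}{y_j}\,\beta_j\geq\beta_j.$$
This proves the first claim by induction. It also shows that
$y_j\beta_{j+1}$ is nondecreasing for $1\leq j<D$. If $y_{D-1}<E_1/2$,
choose $j\leq D-2$ with $y_j\geq E_1/2>y_{j+1}$. Then
$E_1^2/4\leq y_j\beta_{j+1}\leq y_{D-1}\beta_D\leq y_{D-1}E_1$.
\end{proof}

The last two lemmas describe how $\nu_D$ changes when we raise $D$ and
when we add a form.

\begin{lemma}\label{l:separation}
The sequence $\nu_D(\Pi)/D^{1/4}$ is nondecreasing.
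\end{lemma}

\begin{proof}
Let $x>\nu_{D+1}(\Pi)$ and $E=e^{xt}\Pi$, so that $E_1=x$. By
Lemma~\ref{l:ratios}, $E_j/E_{j-1}\geq x/4D$ for $1\leq j\leq D$. If
$0<\delta<x/4D$ and $j\leq D$, then
$(e^{-\delta t}E)_j=\sum_l(-\delta)^lE_{j-l}/l!$ is an alternating sum with
strictly decreasing terms, so it is positive. Hence
$\nu_D(\Pi)\leq(1-1/4D)\nu_{D+1}(\Pi)$. Finally,
$1-1/4D\leq(1+1/D)^{-1/4}$.
\end{proof}

\begin{lemma}\label{l:increment}
Let $0<\eta\leq1/2$ and $1\leq a\leq i$, and let $P\in\mathcal P$ have
$b_2\geq4i/\eta^2$. Put $x=\nu_i((1-t^a)P)$ and $E=e^{xt}P$. Then $E$ is
$i$-positive, and $E_{j-1}\leq\eta E_j$ for $j<i$. Moreover
$p=E_{i-a}/E_{i-1}$ satisfies $p\leq1$ and
$$p\leq x-\nu_i(P)\leq(1+2\eta)p.$$
\end{lemma}

\begin{proof}
If $i=1$ then $p=1$ and $x=\nu_1(P)+1$, so assume $i\geq2$. Let
$u>\nu_i(P)$, let $G=e^{ut}P$, and let $\lambda=G_{i-1}/G_{i-2}$. Since
$G_i>0$, equation \eqref{e:rec} gives $G_1\lambda\geq b_2$, while
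$G_1\leq4i\lambda$ by Lemma~\ref{l:ratios}. So $\lambda\geq1/\eta$, and
thus $G_{j-1}\leq\eta G_j$ for all $j<i$. These inequalities persist at
$u=\nu_i(P)$. At that value $G$ is therefore $(i-1)$-positive, and so
$G_i=0$.

The same argument applies to $(1-t^a)P$. It shows that $(1-t^a)E$ is
$(i-1)$-positive and that $E_i=E_{i-a}$. Hence $E$ is $i$-positive and
$x>\nu_i(P)$. The first paragraph now gives $E_{j-1}\leq\eta E_j$ for
$j<i$, so $p\leq1$.

On the interval $[\nu_i(P),x]$ the function $q(u)=G_i/G_{i-1}$ goes from
$0$ to $p$. Its derivative is $1-qG_{i-2}/G_{i-1}$, which is nonnegative
by Lemma~\ref{l:ratios}. So $0\leq q\leq1$, and hence
$1-\eta\leq q'\leq1$. The last claim follows.
\end{proof}

\section{Proof of the main theorem}

To use Lemma~\ref{l:kernel} we need to bound $A/(0:_A\m^k)$ from below. We
do this in terms of linear sections of $A$. If $Q$ is a graded quotient of
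$S$ and $\ell_1,\ell_2,\dots$ are linear forms, we write
$Q^{(M)}=Q/\langle\ell_1,\dots,\ell_M\rangle$.

\begin{definition}
Let $c=(c_{j,M})_{j,M\geq0}$ be a finitely supported array of nonnegative
real numbers. We say that $c$ \emph{bounds} a polynomial $U(t)$
\emph{through degree $D$} if
$$U\equiv\sum c_{j,M}\,t^j(1-t)^M\pmod{t^{D+1}}$$
and, for every $Q$ and all linear forms $\ell_1,\ell_2,\dots$,
$$U\cdot H_Q\leq_D\sum c_{j,M}\,t^jH_{Q^{(M)}}.$$
We say that $c$ is \emph{adapted} to $(E,D)$ if, whenever $c_{j,M}>0$, we
have $j<D$, the series $(1-t)^{M-1}E$ is $(D-j)$-positive, and the series
$(1-t)^{M+1}E$ is not.
\end{definition}

Thus each term of an adapted array is within one linear form of the
threshold for its own degree.

\begin{proposition}\label{p:slicing}
Let $D\geq1$, let $E$ be admissible and $D$-positive, and put
$\Lambda=E_D/E_{D-1}$. Then some array adapted to $(E,D)$ bounds
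$1-\Lambda t$ through degree $D$.
\end{proposition}

\begin{proof}
We use induction on $D$, and then on the number of $M\geq0$ for which
$(1-t)^ME$ is $D$-positive. This number is finite, since the linear
coefficient of that series is $E_1-M$. Given $Q$, let $Q'=Q/(0:_Q\ell_1)$.
Then
\begin{equation}\label{e:slice}
H_Q=H_{Q^{(1)}}+tH_{Q'},\qquad H_{Q'}\leq_DH_Q.
\end{equation}

Suppose first that $E'=(1-t)E$ is not $D$-positive. Then $\Lambda\leq1$ by
Lemma~\ref{l:ratios}. Take $c_{0,0}=1-\Lambda$, $c_{0,1}=\Lambda$, and all
other entries zero. This array is adapted, and it bounds $1-\Lambda t$
because $(1-t)H_Q\leq_DH_{Q^{(1)}}$.

Now suppose that $E'$ is $D$-positive. Put $\Lambda'=E'_D/E'_{D-1}$ and
$$\theta=\Lambda-\Lambda'
=\frac{E_{D-1}^2-E_DE_{D-2}}{E_{D-1}E'_{D-1}}.$$
By Lemma~\ref{l:ratios} we have $\theta\geq0$. There is an identity
\begin{equation}\label{e:split}
1-\Lambda t=(1-\Lambda't)(1-t)+t(1-\theta-\Lambda't).
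\end{equation}
Writing $1-\Lambda t=(1-\Lambda't)-\theta t$ and using \eqref{e:slice}, we
get the matching inequality
\begin{equation}\label{e:splitQ}
(1-\Lambda t)H_Q\leq_D(1-\Lambda't)H_{Q^{(1)}}
+t(1-\theta-\Lambda't)H_{Q'}.
\end{equation}

By induction there is an array $c'$, adapted to $(E',D)$, which bounds
$1-\Lambda't$ through degree $D$. If $D=1$ then $\theta=1$, so the last
terms of \eqref{e:split} and \eqref{e:splitQ} vanish through degree $D$,
and we put $c''=0$. If $D\geq2$, multiply \eqref{e:split} by $E$ and
compare coefficients of $t^D$. This gives
$(1-\theta)E_{D-1}=\Lambda'E_{D-2}$, so $1-\theta-\Lambda't$ is a positive
multiple of $1-(E_{D-1}/E_{D-2})t$. By induction it is bounded through
degree $D-1$ by an array $c''$ adapted to $(E,D-1)$.

Set $c_{j,M}=c'_{j,M-1}+c''_{j-1,M}$. This array is adapted to $(E,D)$,
and \eqref{e:split} gives the required congruence. For the inequality, use
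\eqref{e:splitQ}. Apply $c'$ to $Q^{(1)}$ with the forms
$\ell_2,\ell_3,\dots$, apply $c''$ to $Q'$, and note that $(Q')^{(M)}$ is
a quotient of $Q^{(M)}$.
\end{proof}

\begin{proposition}\label{p:survive}
Let $2\leq k\leq i$, let $E$ be admissible and $i$-positive, and put
$p_k=E_{i-k}/E_{i-1}$. There is an array $c^k$, adapted to $(E,i)$ and
supported on $j\geq1$, such that
\begin{equation}\label{e:congruence}
p_kt-t^k\equiv\sum c^k_{j,M}\,t^j(1-t)^M\pmod{t^{i+1}},
\end{equation}
and such that for every graded quotient $A$ of $S$ and all linear forms
$\ell_1,\ell_2,\dots$,
\begin{equation}\label{e:survive}
p_k(H_A-H_{A^{(1)}})\leq_it^kH_{A/(0:_A\m^k)}
+\sum c^k_{j,M}\,t^jH_{A^{(M)}}.
\end{equation}
\end{proposition}

\begin{proof}
There is a telescoping sum
$$p_kt-t^k=\sum_{l=1}^{k-1}\frac{E_{i-k}}{E_{i-l}}\,t^l
\Big(1-\frac{E_{i-l}}{E_{i-l-1}}\,t\Big).$$
Apply Proposition~\ref{p:slicing} to the $l$th bracket with $D=i-l$.
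Shifting, scaling and adding the resulting arrays, we obtain an array
$c^k$ that is adapted to $(E,i)$, is supported on $j\geq1$, and bounds
$p_kt-t^k$ through degree $i$.

Fix $m\leq i$, and let $Q$ be the quotient of $A$ by the ideal generated
by $(0:_A\m^k)_{m-k}$. Then $Q_m=A_m$ and
$Q_{m-k}=(A/(0:_A\m^k))_{m-k}$. Also
$$\dim A_m-\dim A^{(1)}_m=\dim\ell_1Q_{m-1}\leq\dim Q_{m-1}.$$
On the other hand,
$p_k\dim Q_{m-1}\leq\dim Q_{m-k}+\sum c^k_{j,M}\dim Q^{(M)}_{m-j}$, and
$Q^{(M)}$ is a quotient of $A^{(M)}$. This proves \eqref{e:survive} in
degree $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:variables}]
The hypothesis $n\geq10^6D$ gives $\eta\leq1/100$ and $D\leq\eta^2n$, so
$(\sqrt n+\sqrt D)^2\leq(1+3\eta)n$. The claims about $\tau$ now follow
from Lemma~\ref{l:nu}(3). We will use the inequality $e^u\leq1+u+u^2$,
valid for $|u|\leq1$.

\smallskip
\emph{Notation.}
For $0\leq s\leq r$ and $N\geq0$, let $H_{s,N}=\sum_ih(s,N,i)t^i$ be the
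Hilbert series of the quotient of $S$ by $N$ general linear forms and
general forms of degrees $a_1,\dots,a_s$. Put
$$\Pi_s=\prod_{l\leq s}(1-t^{a_l}),\qquad
P_{s,N}=e^{-2Dt^2/\eta^2}(1-t)^N\Pi_s,$$
and $\nu(s,N,i)=\nu_i(P_{s,N})$ for $1\leq i\leq D$. Then
$\nu(s,N,i)\geq N$. The exponential factor is there so that
Lemma~\ref{l:increment} applies to every $P_{s,N}$. In particular, raising
$s$ or $N$ by one raises $\nu(s,N,i)$ by an amount between $0$ and $2$. The
factor costs little, since Lemma~\ref{l:nu}(2) with $z=\eta/2$ gives
\begin{equation}\label{e:padding}
\nu_D(e^{-2Dt^2/\eta^2})\leq4D/\eta\leq4\eta n.
\end{equation}
For $0\leq N<4n$, let $W(N,i)\geq1$ be the coefficient of $t^i$ in
$(1-t)^{N-4n}$. For $i\leq D$ we have
\begin{equation}\label{e:W}
W(N,i)\leq W(0,D)\leq(5en/D)^D\leq(n/D)^{2D}=e^{2\eta^2n}.
\end{equation}

\smallskip
\emph{Removing one form.}
Fix $(s,N,i)$ with $s\geq1$ and $a=a_s\leq i\leq D$. Let $x=\nu(s,N,i)$,
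and assume $x\leq4n-2$. By Lemma~\ref{l:increment} the series
$E=e^{xt}P_{s-1,N}$ is $i$-positive. Let $k$ run over the positive
multiples of $a$ that are at most $i$, and take $p_k$ and $c^k$ from
Proposition~\ref{p:survive}. Write $p=p_a$ and $\bar p=\sum_kp_k$.
Lemma~\ref{l:increment} gives $p\leq1$ and
$\bar p\leq p/(1-\eta^2)\leq(1+\eta)p$, as well as
\begin{equation}\label{e:steps}
\begin{split}
p&\leq x-\nu(s-1,N,i)\leq(1+2\eta)p,\\
1&\leq\nu(s,N+1,i)-x\leq1+2\eta.
\end{split}
\end{equation}
Suppose that $c^k_{j,M}>0$, and let $M'=\max(M-1,0)$. Since $c^k$ is
adapted and $E$ is $i$-positive,
$$N+M'\leq\nu(s-1,N+M',i-j)<x\leq\nu(s-1,N+M+1,i-j).$$
Therefore $1\leq j<i$, and
\begin{equation}\label{e:branches}
N+M<x+1,\qquad x-2\leq\nu(s,N+M,i-j)\leq x+4.
\end{equation}
Multiply \eqref{e:congruence} by $(1-t)^{N-4n}$ and take the coefficient
of $t^i$. Since $W(N+1,i)+W(N,i-1)=W(N,i)$, we obtain
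\begin{multline}\label{e:weights}
p_kW(N+1,i)+W(N,i-k)\\
+\sum c^k_{j,M}W(N+M,i-j)=p_kW(N,i).
\end{multline}
Finally, choose a general $B$ with Hilbert series $H_{s-1,N}$, then a
general $f\in S_a$, and then general linear forms. Then
Lemma~\ref{l:kernel} applies to $A=B/fB$, and $H_{A^{(M)}}=H_{s,N+M}$ for
all $M$.

\smallskip
\emph{Proof of (1).}
For $0\leq N\leq n$ define integers $R(s,N,i)$ by
$$\sum_iR(s,N,i)t^i=\frac{H_{s,N}}{\Pi_s}-(1-t)^{N-n}.$$
They vanish if $s=0$ or $i=0$, and we must show that $R(r,0,i)=0$ for
$i\leq D$. Let $K=\sum K_it^i$ record the kernel dimensions of $f$ on $B$,
as in Lemma~\ref{l:kernel}. Then $H_{s,N}=(1-t^{a_s})H_{s-1,N}+K$, so
\begin{equation}\label{e:R}
R(s,N,i)-R(s-1,N,i)=(K/\Pi_s)_i.
\end{equation}
In particular $R(s,N,i)\geq0$. Since $e^{nt}\Pi$ is $D$-positive, we have
$$1/\Pi_s\leq_D1/\Pi\leq_De^{nt}\leq_D(1-t)^{-n}.$$
This gives the crude bound $R(s,N,i)\leq W(0,D)$ for $i\leq D$.

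Put
$$\psi(s,N,i)=\nu(s,N,i)-(n-1)+10\eta(n-N)+4i.$$
We claim that for $0\leq N\leq n$ and $1\leq i\leq D$,
\begin{equation}\label{e:claim1}
R(s,N,i)\leq W(0,D)\,W(N,i)\,e^{\eta\psi(s,N,i)}.
\end{equation}
We use induction on $s$, then on $i$, and then descending induction on
$N$. The case $s=0$ is clear. If $\nu(s,N,i)\geq n-1$, and in particular if
$N=n$, then $\psi\geq0$ and the crude bound suffices. If $a_s>i$, then
neither side changes when $s$ is replaced by $s-1$.

In the remaining case we remove one form as above. Here $x<n-1$, so
$N+1<n$, and $N+M<n$ whenever $c^k_{j,M}>0$. Lemma~\ref{l:kernel}(2) and
\eqref{e:survive} give
$$K\leq_i\sum_k\Big(t^kH_{s,N}+p_k(H_{s,N+1}-H_{s,N})
+\sum c^k_{j,M}\,t^jH_{s,N+M}\Big).$$
Multiply by $1/\Pi_s$, which has nonnegative coefficients, and express
each $H_{s,N+M}/\Pi_s$ in terms of $R$. The powers of $1-t$ cancel through
degree $i$, by \eqref{e:congruence}. With \eqref{e:R}, this leaves
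\begin{multline*}
(1+\bar p)R(s,N,i)\leq R(s-1,N,i)+\bar p\,R(s,N+1,i)\\
+\sum_k\Big(R(s,N,i-k)+\sum c^k_{j,M}R(s,N+M,i-j)\Big).
\end{multline*}
We compare the values of $\psi$ on the right with $\psi(s,N,i)$. By
\eqref{e:steps}, the value at $(s-1,N,i)$ is smaller by at least $p$, and
the value at $(s,N+1,i)$ is larger by at most $1-8\eta$. Terms of degree
zero vanish. In all other terms $\psi$ is no larger, by \eqref{e:branches}
and Lemma~\ref{l:nu}(1). By induction and \eqref{e:weights}, the
right-hand side is at most
$$W(0,D)\,W(N,i)\,e^{\eta\psi(s,N,i)}
\big(e^{-\eta p}+\bar p\,e^{\eta(1-8\eta)}\big).$$
The last bracket is at most $1+\bar p$, because
$$\bar p\,(e^{\eta(1-8\eta)}-1)\leq(1+\eta)p(\eta-7\eta^2)
\leq p(\eta-\eta^2)\leq1-e^{-\eta p}.$$
This proves \eqref{e:claim1}.

By \eqref{e:padding} and Lemma~\ref{l:nu}(1) we have
$\nu(r,0,i)\leq(1-16\eta)n$, so
$\psi(r,0,i)\leq-6\eta n+4D+1\leq-5\eta n$. Now \eqref{e:W} and
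\eqref{e:claim1} give $R(r,0,i)\leq e^{-\eta^2n}<1$. Hence $R(r,0,i)=0$.

\smallskip
\emph{Proof of (2).}
Discarding forms can only increase $H(S/I,D)$. So we may replace $r$ by
the least $s$ with $\nu(s,0,D)\geq(1+20\eta)n$. This $s$ is positive by
\eqref{e:padding}, and therefore
$$(1+20\eta)n\leq\nu(r,0,D)\leq(1+20\eta)n+2\leq2n.$$
It follows that $\nu(s,N,i)\leq4n-2$ whenever $N<n$. Put
$$\varphi(s,N,i)=(1+7\eta)n-\nu(s,N,i)+10\eta(n-N)+4i.$$
We claim that for $0\leq N<4n$ and $1\leq i\leq D$,
\begin{equation}\label{e:claim2}
h(s,N,i)\leq W(N,i)\,e^{\eta\varphi(s,N,i)}.
\end{equation}
We use the same induction. If $N\geq n$ then $h(s,N,i)=0$, so let $N<n$.
If $s=0$, then $\nu(0,N,i)\leq(1+7\eta)n$ by \eqref{e:padding} and
Lemma~\ref{l:nu}. Thus $\varphi\geq0$, and the claim holds because
$h(0,N,i)\leq W(N,i)$. If $a_s>i$ we may again replace $s$ by $s-1$.

Otherwise we remove one form, this time using only $k=a$.
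Lemma~\ref{l:kernel}(1) and \eqref{e:survive} give
\begin{multline*}
(1+p)h(s,N,i)\leq h(s-1,N,i)+p\,h(s,N+1,i)\\
+\sum c^a_{j,M}h(s,N+M,i-j).
\end{multline*}
By \eqref{e:steps} and \eqref{e:branches}, the value of $\varphi$ at
$(s-1,N,i)$ exceeds $\varphi(s,N,i)$ by at most $(1+2\eta)p$. In every
other term on the right it is smaller than $\varphi(s,N,i)$ by at least
$1+10\eta$. By induction and \eqref{e:weights}, it is enough to check that
$$e^{\eta(1+2\eta)p}+p\,e^{-\eta(1+10\eta)}\leq1+p
\qquad\text{for }0\leq p\leq1.$$
The left-hand side is convex in $p$. It equals $1$ at $p=0$, and at $p=1$
it is at most $2-8\eta^2+3\eta^2<2$. This proves \eqref{e:claim2}.

Since $\varphi(r,0,D)\leq-3\eta n+4D<-2\eta n$, it follows from
\eqref{e:W} that $h(r,0,D)<1$. Hence $H(S/I,D)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $\eta(D)=\sqrt{(D/n)\log(n/D)}$, which increases for $D\leq n/e$.
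Let $\eta=\eta(\tau)$, so that $\varepsilon=200\eta<1$. We have
$\tau\geq2$, and Lemma~\ref{l:nu}(3) gives
$$\nu_{\tau-1}(\Pi)\leq(1+3\eta)n,\qquad\nu_\tau(\Pi)\geq n.$$
If $1\leq D\leq(1-\varepsilon)(\tau-1)$, then by Lemma~\ref{l:separation}
$$\nu_D(\Pi)\leq(1-\varepsilon/4)(1+3\eta)n\leq(1-20\eta(D))n.$$
So $H(S/I,D)=F_D$ by Theorem~\ref{t:variables}(1). Now let
$D=\lceil(1+\varepsilon)\tau\rceil$. Then $D\leq2\tau$, so
$\eta(D)\leq\sqrt2\,\eta$, and
$$\nu_D(\Pi)\geq(1+\varepsilon)^{1/4}n\geq(1+\varepsilon/6)n
\geq(1+20\eta(D))n.$$
By Theorem~\ref{t:variables}(2), $S/I$ vanishes in degree $D$, and hence
in all higher degrees.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:explicit}]
For $0<z<1$, Lemma~\ref{l:nu}(2) reads
\begin{equation}\label{e:tree}
\nu_D(\Pi)\leq\frac Dz+\sum_{i=1}^r\frac{a_iz^{a_i-1}}{1-z^{a_i}}.
\end{equation}
Each summand is at most $2z/(1-z^2)$. If
$1\leq D\leq\min(n^2/10r,\,n/10^6)$, then $z=2D/n$ gives
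$\nu_D(\Pi)<0.91n$, while $20\eta(D)<0.08$. So (1) follows from
Theorem~\ref{t:variables}(1).

For (2), let
$$\mu(D)=\min_{z>0}\Big(\frac Dz+drz^{d-1}\Big)=n\,(D/T)^{(d-1)/d}.$$
The minimum is attained at $z^d=D/(d(d-1)r)$. The hypotheses give
$T\to\infty$ and $T=o(n)$. We claim that $\nu_D(\Pi)\sim\mu(D)$ if $D/T$
tends to a positive constant. The minimizing $z$ tends to zero, so
\eqref{e:tree} gives the upper bound.

For the lower bound, let $x>\nu_D(\Pi)$ and $E=e^{xt}\Pi$, and put
$m=\lfloor\sqrt D\rfloor$. The numbers $y_j$ of Lemma~\ref{l:ratios} are
nonincreasing and lie in $(0,x]$. So there is a $j$ with
$D-md\leq j\leq D$ and $y_{j-d+1}-y_j\leq x/m$. Put $D'=j-d+1$ and
$z=D'/y_{D'}=E_{D'-1}/E_{D'}$. By \eqref{e:rec} and Lemma~\ref{l:ratios},
$$x\geq y_j+dr\,\frac{E_{j-d}}{E_{j-1}}
\geq\frac{D'}z-\frac xm+drz^{d-1}\geq\mu(D')-\frac xm.$$
Since $D'\sim D$ and $m\to\infty$, the claim follows.

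Taking $D\sim(1\pm\delta)T$ in Lemma~\ref{l:nu}(3), for each fixed
$0<\delta<1$, we get $\tau\sim T$. In particular $\tau=o(n)$, and
Theorem~\ref{t:main} gives the remaining assertions.
\end{proof}

\begin{remark}
Theorem~\ref{t:variables} shows that the conjecture can fail in a degree
$D\leq n/10^6$ only if $|\nu_D(\Pi)-n|<20\eta(D)n$. By
Lemma~\ref{l:separation} we have
$\nu_{D+1}(\Pi)\geq(1+1/D)^{1/4}\nu_D(\Pi)$. So if $\tau^3\log n$ is at
most a sufficiently small constant times $n$, then in characteristic zero
Conjecture~\ref{c:froberg} holds in every degree with at most one
exception.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Anick}
D.~J. Anick, \emph{Thin algebras of embedding dimension three},
J. Algebra \textbf{100} (1986), 235--259.

\bibitem{Aubry}
M.~Aubry, \emph{S\'erie de Hilbert d'une alg\`ebre de polyn\^omes
quotient}, J. Algebra \textbf{176} (1995), 392--416.

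\bibitem{BFS}
M.~Bardet, J.-C. Faug\`ere and B.~Salvy, \emph{On the complexity of
Gr\"obner basis computation of semi-regular overdetermined algebraic
equations}, Proc. International Conference on Polynomial System Solving,
Paris, 2004, 71--75.

\bibitem{BDL}
M.~Boij, E.~Dannetun and S.~Lundqvist, \emph{Independence of generic forms
and the Fr\"oberg conjecture}, arXiv:2605.03872.

\bibitem{CM}
G.~Caviglia and D.~Maclagan, \emph{Some cases of the Eisenbud-Green-Harris
conjecture}, Math. Res. Lett. \textbf{15} (2008), 427--433.

\bibitem{EGH}
D.~Eisenbud, M.~Green and J.~Harris, \emph{Higher Castelnuovo theory},
Ast\'erisque \textbf{218} (1993), 187--202.

\bibitem{Froberg}
R.~Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras},
Math. Scand. \textbf{56} (1985), 117--144.

\bibitem{Green}
M.~Green, \emph{Restrictions of linear series to hyperplanes, and some
results of Macaulay and Gotzmann}, Lecture Notes in Math. \textbf{1389},
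Springer, 1989, 76--86.

\bibitem{HLSZ}
K.~He, Q.~Li, X.~Sun and J.~Zhang, \emph{Quantum Lov\'asz local lemma:
Shearer's bound is tight}, Proc. STOC 2019; arXiv:1804.07055.

\bibitem{HL}
M.~Hochster and D.~Laksov, \emph{The linear syzygies of generic forms},
Comm. Algebra \textbf{15} (1987), 227--239.

\bibitem{MM}
J.~Migliore and R.~M. Mir\'o-Roig, \emph{Ideals of general forms and the
ubiquity of the weak Lefschetz property}, J. Pure Appl. Algebra
\textbf{182} (2003), 79--107.

\bibitem{Nenashev}
G.~Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal
degrees}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 272--276.

\bibitem{OpenAI}
OpenAI, \emph{Commuting division-coefficient forms and the Artinian
Eisenbud--Green--Harris conjecture}, preprint, September 2026,
github.com/openai/math.

\bibitem{Shearer}
J.~B. Shearer, \emph{On a problem of Spencer}, Combinatorica \textbf{5}
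(1985), 241--245.

\bibitem{Stanley}
R.~P. Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the
Sperner property}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980),
168--184.

\bibitem{Wang}
Q.~Wang, \emph{Fr\"oberg's conjecture for products of linear forms: split
powers and inherited syzygies}, arXiv:2608.24797.

\end{thebibliography}

\end{document}
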